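# One Bit per Scale: A short proof that minor-closed classes have small sparse induced-universal graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Dujmović, Gavoille, Joret, Micek, Morin and Wood recently proved that, for each proper minor-closed class, one graph with $n^{1+o(1)}$ vertices and edges contains all $n$-vertex members of the class as induced subgraphs. We give a short elementary proof that uses neither the Graph Minor Structure Theorem nor product structure. The only result it quotes is Mader's bound on the density of graphs excluding a minor. The proof also lowers the bound to $n(\log n)^{O(1)}$, gives adjacency labels of $\log n+O(\log\log n)$ bits, and applies to every class of polynomial expansion.

## 1 Introduction

A graph $U$ is *$n$-induced-universal* for a graph class $\mathcal G$ if each $n$-vertex member of $\mathcal G$ has an induced copy in $U$. If the copies need not be induced, then $U$ is *$n$-subgraph-universal*. One traditionally minimizes the number of vertices in the first setting and the number of edges in the second. For graphs excluding a fixed minor, the best bounds were for a long time $n^{2+o(1)}$ vertices [8, 16] and $O(n^{3/2})$ edges [2], respectively.

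Near-linear bounds came first for planar graphs. Dujmović et al. [9] constructed induced-universal graphs with $n^{1+o(1)}$ vertices, and Esperet, Joret and Morin [15] showed that $n^{1+o(1)}$ edges can be had at the same time. In 2026, Dujmović, Gavoille, Joret, Micek, Morin and Wood extended first the vertex bound [10] and then both bounds [11] to all proper minor-closed classes. Their graph has $n\cdot2^{O((\log n)^{3/4})}$ vertices and edges. (Logarithms are binary.)

### 1.1 New Results

We give a simpler proof of the main theorem of [11], in the following stronger form.

**Theorem 1.** *For every proper minor-closed class $\mathcal G$ there is a constant $C$ such that, for every positive integer $n$, some $n$-induced-universal graph for $\mathcal G$ has at most $n(\log 4n)^C$ vertices and at most $n(\log 4n)^C$ edges.*

The bound on the number of edges is optimal apart from the value of $C$, since forests already require $\Omega(n\log n)$ edges [6].

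An *$f(n)$-bit adjacency labelling scheme* for $\mathcal G$ assigns strings of at most $f(n)$ bits to the vertices of each $n$-vertex graph in $\mathcal G$, so that one fixed function decides from the strings of two vertices whether they are adjacent.

**Theorem 2.** *Every proper minor-closed class has a $(\log n+O(\log\log n))$-bit adjacency labelling scheme.*

The proof only needs to exclude shallow minors, so it gives more at no extra cost.

**Theorem 3.** *The conclusions of Theorems 1 and 2 hold for every class of polynomial expansion.*

Polynomial expansion is defined in Section 2.1. Among hereditary classes, it is equivalent to having strongly sublinear separators [14].

### 1.2 Relation to Recent Work

The proof in [11] starts from a product form of the Graph Minor Structure Theorem [12]. It labels each torso using a slowly changing sequence of B-trees, as in [17]. It extends these labels to weighted vertices, cliques and apex vertices, and then combines them along a rebalanced tree-decomposition. Rotbart [22] sharpened the B-trees and obtained labels of $\log n+O(\log\log n)$ bits for planar graphs. Within the framework of [10], this gave $\log n+O(\sqrt{\log n\log\log n})$ bits for proper minor-closed classes, the best previous bound that we know.

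We use none of these steps. Each vertex receives a binary *address* of at most $\log n+O(1)$ bits. To choose the $j$th bit, we delete a set $E_j$ of edges so that the treewidth becomes small. We then set aside some heavy vertices, whose addresses have already ended, so that each remaining component has at most about a $2^{-j}$ fraction of the total weight. All vertices of a component receive the same $j$th bit.

The main point is that *the decompositions for different $j$ need not refine one another*. In a recursive decomposition, the ends of a cut edge have unrelated addresses from the cut onwards. Here an edge of $E_j$ causes a disagreement in bit $j$ only. The sets $E_j$ can be chosen to overlap very little, so a vertex can describe an out-neighbour by a few corrections to its own address. A discrepancy argument ensures that few vertices share an address.

Several ingredients are known, and we prove them only for completeness. Lemma 4 is standard, and Lemma 5 is a case of the Beck–Fiala theorem [3]. Lemma 6 is an edge version of a theorem of Dvořák [13], proved by the method of Plotkin, Rao and Smith [21], which builds on Alon, Seymour and Thomas [1]. Lemma 9 is a routine use of multiplicative weights.

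Other ideas also have precedents. Labelling a vertex by its out-neighbours goes back to [18, 5], and giving short labels to heavy vertices is central to [10, 11]. Simultaneous bisection was used for universal graphs of bounded-degree classes in [4]. Krauthgamer and Lee [19] built coordinates from separate decompositions at different scales. To our knowledge, the address construction of Section 3 and its application are new.

**Organization of the Paper.**

- Section 2 proves the three known tools.
- Section 3 constructs the addresses.
- Section 4 defines the universal graph and proves the theorems.
- Section 5 discusses constants, algorithms and a shortcut.

## 2 Building blocks

Graphs are finite and simple. We write $[h]:=\{1,\dots,h\}$, and $\{0,1\}^{\le h}$ for the set of binary strings of length at most $h$. The length of a string $x$ is $|x|$. For a real function $w$ and a subset $X$ of its domain, $w(X):=\sum_{x\in X}w(x)$. For vertex weights, $w(H):=w(V(H))$. Treewidth is denoted by $\operatorname{tw}$. In an oriented graph, $v\to u$ denotes an edge with tail $v$ and head $u$.

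### 2.1 Shallow Minors

A *model* of $H$ in $G$ is a family $(B_x:x\in V(H))$ of disjoint vertex sets, called *branch sets*, such that each $G[B_x]$ is connected and $G$ has an edge between $B_x$ and $B_y$ whenever $xy\in E(H)$. The model has *depth $\rho$* if each $G[B_x]$ has radius at most $\rho$. A *clique model* is a model of a complete graph.

A class $\mathcal G$ has *polynomial expansion* if there is a polynomial $p$ such that $|E(H)|\le p(\rho)|V(H)|$ whenever $H$ has a depth-$\rho$ model in a member of $\mathcal G$. Mader [20] proved that, for each $r$, the ratio $|E(H)|/|V(H)|$ is bounded over all $K_r$-minor-free graphs $H$. Hence every proper minor-closed class has polynomial expansion, with $p$ constant. It therefore suffices to prove Theorem 3.

We use two consequences of the definition.

- **(F1)** There is a positive integer $d$ such that every graph in $\mathcal G$ has an orientation with outdegrees at most $d$. To see this, repeatedly remove a vertex of degree at most $2p(0)$, directing its remaining edges away from it.
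- **(F2)** No graph in $\mathcal G$ has a depth-$\rho$ model of $K_r$ with $r>2p(\rho)+1$.

### 2.2 Weighted Separators

**Lemma 4.** *Let $G$ be a graph with $\operatorname{tw}(G)<t$ and nonnegative vertex weights $w$, and let $m>0$. Then there is a set $Y$ of at most $t\,w(G)/m$ vertices such that every component of $G-Y$ has weight at most $m$.*

*Proof.* We use induction on $|V(G)|$. If $w(G)\le m$, take $Y=\emptyset$. Otherwise, root a tree-decomposition whose bags $B_x$ have size at most $t$. Let $V_x$ be the union of the bags at $x$ and its descendants, and choose a deepest node $x$ with $w(V_x)>m$. A component of $G-B_x$ that meets $V_x$ lies in $V_y$ for some child $y$ of $x$, so it has weight at most $m$. Let $Y$ consist of $B_x$ and the set given by induction for $G-V_x$. Then $|Y|\le t+t(w(G)-m)/m=t\,w(G)/m$. ∎

### 2.3 Balanced Colourings

**Lemma 5.** *Let $\mathcal P$ and $\mathcal Q$ be partitions of a finite set with nonnegative weights $w$. Suppose that $m>0$ and $w(P)\le m$ for all $P\in\mathcal P$. Then each part of $\mathcal P$ can be coloured $0$ or $1$ so that, in every $Q\in\mathcal Q$, the elements of either colour have total weight at most $w(Q)/2+m$.*

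*Proof.* We maintain numbers $x_P\in[0,1]$, all initially $1/2$. Call $P$ *floating* if $0<x_P<1$. Call $Q$ *active* if its elements in floating parts have total weight more than $m$.

As long as some part is floating, there are fewer active parts than floating parts, because each floating part has weight at most $m$. Thus we can move the floating coordinates along a line on which $\sum_Px_P\,w(P\cap Q)$ is constant for every active $Q$. Move until one of them reaches $0$ or $1$, and repeat until no part is floating. Give $P$ the colour $x_P$.

When $Q$ is first inactive, its sum still equals $w(Q)/2$. After that the sum changes by at most $m$ in total. Its final value is the weight of colour $1$ in $Q$, so both colours have weight within $m$ of $w(Q)/2$. ∎

### 2.4 Reducing Treewidth Cheaply

**Lemma 6.** *Let $G$ be an $n$-vertex graph with edge costs $c:E(G)\to[1,\infty)$, and let $\epsilon>0$. Let $\ell$ and $r$ be positive integers such that $(1+\epsilon)^{\ell-1}>c(E(G))$ and $G$ has no depth-$2\ell$ model of $K_r$. Then there is a set $F\subseteq E(G)$ with*
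$$c(F)\le\epsilon\,c(E(G))\log n\qquad\text{and}\qquad\operatorname{tw}(G-F)<2r^2\ell .$$

*Proof.* For $R\subseteq V(G)$, let $c[R]$ be the total cost of the edges of $G[R]$. We prove the following claim by induction on $|R|$. The lemma is the case $R=V(G)$ and $\mathcal B=\emptyset$.

> Let $\mathcal B$ be a depth-$2\ell$ clique model in $G-R$ whose branch sets have size at most $2r\ell$, and let $B$ be their union. Then there is a set $F\subseteq E(G[R])$ of cost at most $\epsilon\,c[R]\log|R|$ such that $G[R\cup B]-F$ has a tree-decomposition with bags of size at most $2r^2\ell$, one of which contains $B$.

Note that $|\mathcal B|\le r-1$. If $R=\emptyset$, we read the cost bound as $0$ and use the single bag $B$. Now let $R\ne\emptyset$.

*Case 1: two vertices are at distance more than $2\ell$ in $G[R]$, possibly infinite.* The balls of radius $\ell$ around them in $G[R]$ are disjoint, so one of these balls has at most $|R|/2$ vertices. Let $A_i$ be the ball of radius $i$ in $G[R]$ with the same centre.

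Some $i<\ell$ satisfies $c[A_{i+1}]\le(1+\epsilon)c[A_i]$. Otherwise $c[A_1]$ is positive, hence at least $1$, and $c[A_\ell]\ge(1+\epsilon)^{\ell-1}>c(E(G))$, which is impossible. Put $A:=A_i$. The edges between $A$ and $R\setminus A$ lie in $G[A_{i+1}]$ but not in $G[A]$, so they cost at most $\epsilon\,c[A]$ in total.

Let $F$ consist of these edges and the two sets given by induction for $(A,\mathcal B)$ and $(R\setminus A,\mathcal B)$. Join the two tree-decompositions by an edge between bags containing $B$. Since $2|A|\le|R|$,
$$c(F)\le\epsilon\,c[A](1+\log|A|)+\epsilon\,c[R\setminus A]\log|R|\le\epsilon\,c[R]\log|R| .$$

*Case 2: all distances in $G[R]$ are at most $2\ell$.* Let $\mathcal B'$ consist of the branch sets that have a neighbour in $R$. Fix $x\in R$. For each member of $\mathcal B'$, take a shortest path in $G[R]$ from $x$ to a neighbour of that member. Let $D$ consist of $x$ and the vertices of these paths. Then $|D|\le1+2\ell(r-1)\le2r\ell$, and $\mathcal B'\cup\{D\}$ is a depth-$2\ell$ clique model.

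Apply induction to $(R\setminus D,\ \mathcal B'\cup\{D\})$ and keep the resulting set $F$. Attach a new bag $B\cup D$, of size at most $2r^2\ell$, to a bag containing all the branch sets of $\mathcal B'\cup\{D\}$. The sets in $\mathcal B\setminus\mathcal B'$ have no neighbour in $R$, so this is a tree-decomposition of $G[R\cup B]-F$. ∎

## 3 Addresses

Throughout this section, $d$, $h$ and $t$ are positive integers, and we are given:

- a graph $G$, oriented with outdegrees at most $d$;
- sets $E_1,\dots,E_h\subseteq E(G)$ with $\operatorname{tw}(G-E_j)<t$ for every $j$;
- initial weights $w_0:V(G)\to[2^{-h},\infty)$ with $w_0(G)\le1/2$.

### 3.1 The Weight Function

We first increase the weights so that the heavy vertices form a separator at every scale, and so that the out-neighbours of a heavy vertex are nearly as heavy. Any weight we add must itself be separated. We therefore work in rounds, each adding at most half as much weight as the one before.

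**Lemma 7.** *There is a weight function $w\ge w_0$ with $w(G)\le1$ such that:*

- **(W1)** *$w(u)\ge w(v)/(4d)$ for every edge $v\to u$;*
- **(W2)** *for each $j\in[h]$, with $V_j:=\{v:w(v)\le2^{-j}\}$, every component of $(G-E_j)[V_j]$ has weight at most $5th^2\,2^{-j}$.*

*Proof.* We define $w_1,\dots,w_h$ in turn. Given $w_i$ with $i<h$, apply Lemma 4 to $G-E_j$ for each $j\in[h]$, with weights $w_i$ and $m=4th\,2^{-j}$. This gives sets $Y_{i,j}$ with $2^{-j}|Y_{i,j}|\le w_i(G)/(4h)$. Define
$$w_{i+1}(u):=\frac1{4d}\sum_{v:\,v\to u}w_i(v)\;+\sum_{j:\,u\in Y_{i,j}}2^{-j}.$$
Summed over all $u$, each of the two terms contributes at most $w_i(G)/4$. Hence $w_i(G)\le2^{-i-1}$ for all $i$, and $w:=w_0+\dots+w_h$ satisfies $w(G)\le1$.

For an edge $v\to u$ we have $w_0(u)\ge2^{-h}\ge w_h(v)$, and so
$$w(u)\ge w_h(v)+\frac1{4d}\sum_{i<h}w_i(v)\ge\frac{w(v)}{4d}.$$
This proves (W1).

Every vertex of $Y_{i,j}$ has $w$-weight more than $2^{-j}$, so $V_j$ is disjoint from $Y_{i,j}$. A component $H$ of $(G-E_j)[V_j]$ therefore has $w_i(H)\le4th\,2^{-j}$ for each $i<h$. Also $w_h(H)\le2^{-h}\le2^{-j}$. Summing over $i$ proves (W2). ∎

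### 3.2 Choosing the Bits

**Lemma 8.** *There is a map $a:V(G)\to\{0,1\}^{\le h}$, assigning an address to each vertex, such that:*

- **(A1)** *$2^{|a(v)|}\le1/w_0(v)$ for every vertex $v$;*
- **(A2)** *$2^{|a(u)|}\le8d\cdot2^{|a(v)|}$ for every edge $v\to u$;*
- **(A3)** *if both ends of an edge have a $j$th bit and these bits differ, then the edge is in $E_j$;*
- **(A4)** *at most $12th^3$ vertices have any given address.*

*Proof.* Take $w$ and $V_1,\dots,V_h$ from Lemma 7. Since $2^{-h}\le w(v)\le1$, we can prescribe the length $|a(v)|\in\{0,\dots,h\}$ by
$$2^{-|a(v)|-1}<w(v)\le2^{-|a(v)|}.\tag{1}$$
Thus $v$ is to have a $j$th bit exactly when $v\in V_j$. Property (A1) follows from (1) and $w\ge w_0$. Property (A2) follows from (1) and (W1).

We choose the bits for $j=1,\dots,h$ in turn. Let $\mathcal P$ partition $V_j$ into the components of $(G-E_j)[V_j]$. Let $\mathcal Q$ partition $V_j$ according to the first $j-1$ bits. By (W2), Lemma 5 applies with $m=5th^2\,2^{-j}$. Give each vertex of $V_j$ its colour as its $j$th bit. This bit is constant on each component, which proves (A3).

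For a string $x$, let $W(x)$ be the total weight of the vertices whose address begins with $x$. If $|x|=j-1$, then the part of $\mathcal Q$ corresponding to $x$ has weight at most $W(x)$. So, for either bit $\beta$,
$$W(x\beta)\le W(x)/2+5th^2\,2^{-j}.$$
In other words, $2^{|x|}W(x)$ grows by at most $5th^2$ when a bit is appended to $x$. It is at most $1$ for the empty string, so it never exceeds $6th^3$. By (1), each vertex with address exactly $x$ has weight more than $2^{-|x|-1}$. This proves (A4). ∎

## 4 Proof of Theorems 1–3 with Explicit Bounds

Fix a class $\mathcal G$ of polynomial expansion, with $p$ and $d$ as in Section 2.1. Given $n\ge1$, put
$$h:=\lceil\log n\rceil+3,\qquad b:=h+1,\qquad q:=b^{2d},\qquad\epsilon:=\frac1{2d^2qh^2},$$
$$\ell:=1+\left\lceil\frac{h+2\log d}{\epsilon}\right\rceil,\qquad r:=\lfloor2p(2\ell)\rfloor+2,\qquad t:=2r^2\ell,\qquad M:=12th^3 .$$
Each of $b,q,1/\epsilon,\ell,r,t,M$ depends only on $h$ and $\mathcal G$, and is at most polynomial in $h$. Since $1+\epsilon\ge2^\epsilon$, we have
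$$(1+\epsilon)^{\ell-1}\ge d^2\,2^h\ge8d^2n.\tag{2}$$

### 4.1 The Edge Sets

In an oriented graph, a vertex $v$ *sees* an edge if the tail of that edge is $v$ or an out-neighbour of $v$. If the outdegrees are at most $d$, then each vertex sees at most $d+d^2\le2d^2$ edges.

**Lemma 9.** *Let $G\in\mathcal G$ have $n$ vertices and be oriented with outdegrees at most $d$. There are sets $E_1,\dots,E_h\subseteq E(G)$ such that $\operatorname{tw}(G-E_j)<t$ for every $j$ and*
$$\sum_{v\in V(G)}q^{s(v)}\le3n,$$
*where $s(v)$ is the number of indices $j$ for which $v$ sees an edge of $E_j$.*

*Proof.* We choose the sets in turn. Let $s_j(v)$ count only the indices up to $j$, and let $\Phi_j:=\sum_vq^{s_j(v)}$, so that $\Phi_0=n$. We maintain $\Phi_j\le(1+1/h)^jn<3n$.

Given $E_1,\dots,E_j$ with $j<h$, let the cost $c(e)$ of an edge be the sum of $q^{s_j(v)}$ over the vertices $v$ that see $e$. Every edge is seen by its tail, so $c(e)\ge1$. Also $c(E(G))\le2d^2\Phi_j<6d^2n$. By (2) and (F2), Lemma 6 gives a set $E_{j+1}$ with $\operatorname{tw}(G-E_{j+1})<t$ and
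$$c(E_{j+1})\le\epsilon h\cdot2d^2\Phi_j=\frac{\Phi_j}{qh}.$$
The vertices that see an edge of $E_{j+1}$ contribute at most $c(E_{j+1})$ to $\Phi_j$. Their terms are multiplied by $q$, and the other terms do not change. Hence $\Phi_{j+1}\le\Phi_j+q\,c(E_{j+1})\le(1+1/h)\Phi_j$. ∎

### 4.2 The Universal Graph

A *name* is a pair $(x,k)\in\{0,1\}^{\le h}\times[M]$. Let $s\in\{0,\dots,h\}$.

- A name $(y,k')$ is an *$s$-successor* of $(x,k)$ if $2^{|y|}\le8d\cdot2^{|x|}$, and $x$ and $y$ differ in at most $s$ of the positions where both have a bit.
- An *$s$-label* is a pair $(z,S)$, where $z$ is a name and $S$ is a set of at most $d$ $s$-successors of $z$.
- An $s$-label with name $z=(x,k)$ is *short* if $2^{|x|}\le2^hq^{-s}$.

The vertices of $U_n$ are the pairs $(z,S)$ that are short $s$-labels for at least one $s$. Two distinct vertices are adjacent if they can be written as $(z,S)$ and $(z',S')$ so that $z'\in S$ and, for some $s$, the first is a short $s$-label and the second is an $s$-label.

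**Lemma 10.** *Let $L:=(16dbM)^d$. Then $U_n$ has at most $2^{h+1}bML$ vertices and at most $2^{h+1}bdML^2$ edges.*

*Proof.* An $s$-successor $(y,k')$ of a given name $(x,k)$ is determined by four things:

- the length of $y$, with at most $b$ choices;
- the positions where $x$ and $y$ differ, with at most $b^s$ choices;
- the bits of $y$ beyond the end of $x$, with at most $8d$ choices;
- the number $k'$, with $M$ choices.

So each name belongs to at most $(8dMb^{s+1}+1)^d\le Lb^{ds}$ different $s$-labels.

At most $2^{h+1}q^{-s}$ strings $x$ satisfy $2^{|x|}\le2^hq^{-s}$. Since $q=b^{2d}$, there are at most $2^{h+1}MLb^{-ds}$ short $s$-labels. For each such label $(z,S)$, at most $dLb^{ds}$ $s$-labels have their name in $S$. Thus each $s$ accounts for at most $2^{h+1}ML$ vertices and at most $2^{h+1}dML^2$ edges. There are $b$ values of $s$. ∎

### 4.3 The Embedding

*Proof of Theorems 1, 2 and 3.* Since $2^h<16n$, Lemma 10 shows that $U_n$ has at most $n(\log4n)^C$ vertices and edges, for a constant $C$ depending only on $\mathcal G$.

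Let $G\in\mathcal G$ have $n$ vertices. Orient it using (F1), and take $E_1,\dots,E_h$ and $s(v)$ from Lemma 9. Put
$$w_0(v):=2^{-h}q^{s(v)}.$$
Then $w_0(v)\ge2^{-h}$ and $w_0(G)\le3n/2^h\le1/2$, so Lemma 8 provides addresses $a(v)$. By (A4), we can give the vertices distinct names $\nu(v)=(a(v),k(v))$ with $k(v)\in[M]$. Define
$$\lambda(v):=\bigl(\nu(v),\ \{\nu(u):v\to u\}\bigr).$$

Suppose that $v$ sees an edge $u\to u'$. This edge lies in at most $s(v)$ of the sets $E_j$. By (A2) and (A3), $\nu(u')$ is therefore an $s(v)$-successor of $\nu(u)$. It follows that $\lambda(v)$ is an $s(v)$-label, and so is $\lambda(u)$ for every out-neighbour $u$ of $v$. By (A1), $\lambda(v)$ is a short $s(v)$-label.

Hence $\lambda$ is an injection from $V(G)$ to $V(U_n)$, and it sends every edge $v\to u$ to an edge of $U_n$. Conversely, if $\lambda(v)$ and $\lambda(u)$ are adjacent, then the name of one belongs to the set of the other. Names are distinct, so $v\to u$ or $u\to v$. Thus $\lambda$ is an induced embedding of $G$ in $U_n$.

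Finally, $U_n$ depends on $n$ only through $h$. Label $v$ by a self-delimiting encoding of $h$, followed by the index of $\lambda(v)$ in a fixed enumeration of $V(U_n)$. This takes $\log n+O(\log\log n)$ bits, and the tester looks up adjacency in $U_n$. This proves Theorem 3, and with it Theorems 1 and 2. ∎

## 5 Discussion

For a proper minor-closed class, $r$ is a constant. Then $M=h^{O(d)}$ and $L=h^{O(d^2)}$, so $U_n$ has $O(n(\log n)^{cd^2})$ vertices and edges for an absolute constant $c$. We have not tried to optimize the exponent, and we do not know whether it can be made independent of the class.

The proof gives a deterministic polynomial-time algorithm for computing the embedding. Lemma 6 uses breadth-first search and outputs the tree-decompositions that Lemma 4 needs. Lemma 5 is the usual Beck–Fiala rounding algorithm, and the remaining steps evaluate explicit sums.

If the sets $E_1,\dots,E_h$ are known to be disjoint, then Lemmas 6 and 9 are unnecessary. One takes $w_0\equiv2^{-h}$ in Lemma 8, uses all $1$-labels as vertices, and joins two of them when the name of one is in the set of the other. For proper minor-closed classes, disjoint sets with $t=O(h)$ are provided by a theorem of Demaine, Hajiaghayi and Kawarabayashi [7], which refines one of DeVos et al. [8]. This shortens the proof further and lowers the exponent to $O(d)$, but it relies on the Graph Minor Structure Theorem.

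## Statement on AI Use

This paper, including its proofs, was written by an AI system (Claude). It has not been refereed.
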